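# Strong maximum principles for singular minimal varieties of arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** White proved that a stationary $m$-varifold cannot touch a smooth barrier at a strongly $m$-convex point. We treat weakly $m$-convex and nonsmooth barriers, in every codimension. For a Lipschitz barrier, the contact set is itself a minimal set in the viscosity sense and satisfies a lower area bound. A stationary integral varifold with connected support that touches such a barrier lies in it. For barriers with no regularity at all, a nonempty contact set has positive $\mathcal H^{m-2+1/m}$ measure. For area-minimizing currents it has positive $\mathcal H^{m-1}$ measure, and this is sharp.

## 1. Introduction

Let $M$ be a smooth Riemannian $n$-manifold without boundary, not necessarily complete. Let $1\le m<n$ and $h\ge0$. Varifolds are general $m$-varifolds. For a varifold $V$ with weight $\mu_V$, put
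$$\Phi_V(X)=\delta V(X)+h\int|X|\,d\mu_V .$$
We say that $V$ has *mean curvature at most $h$* if $\Phi_V(X)\ge0$ for all compactly supported $C^1$ vector fields $X$.

For an $m$-plane $P$, let $\operatorname{tr}_P$ be the trace over $P$, and let $\nabla^Pf$ be the projection of $\nabla f$ to $P$. Put
$$Lf=\max_P\operatorname{tr}_P\nabla^2f+h|\nabla f| .$$
This operator is subadditive and positively homogeneous.

Following White [W2], a closed set $S\subset M$ is an **$(m,h)$-set** if $Lf(x)\ge0$ whenever $f$ is smooth and $f|_S$ has a local minimum at $x$. Supports of varifolds with mean curvature at most $h$ are $(m,h)$-sets [W2, 2.8]. Local Hausdorff limits of $(m,h)$-sets are also $(m,h)$-sets, since strict local minima persist under approximation.

For an open set $\Omega\subset M$, write
$$Z=M\setminus\Omega,\qquad N=\overline\Omega,\qquad d=\operatorname{dist}(\cdot,Z).$$
We call $\Omega$ **$(m,h)$-convex** if, whenever $f$ is smooth, $f|_Z$ has a local maximum at $q$, and $\nabla f(q)\ne0$, we have
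$$\operatorname{tr}_Q\nabla^2f(q)\le-h|\nabla f(q)|\quad\text{for every $m$-plane }Q\perp\nabla f(q).\tag{1}$$

If $N$ is a smooth domain with inward principal curvatures $\kappa_1\le\dots\le\kappa_{n-1}$, this says exactly that $\kappa_1+\dots+\kappa_m\ge h$. The class is closed under finite intersections. When $m=n-1$ and $h=0$, it contains the complement of every $(m,0)$-set. To see this, normalize $f(q)=0$, test with $-f-\Lambda f^2$, and let $\Lambda\to\infty$.

### Previous results

*Strict barriers.* White [W1, Theorems 1 and 5] considered a smooth domain $N$ and varifolds in $N$ such that
$$\Phi_V(X)\ge0\quad\text{whenever }X\cdot\nu_N\ge0\text{ on }\partial N,\tag{2}$$
where $\nu_N$ is the inward normal. He proved that they stay a uniform distance away from any point where $\kappa_1+\dots+\kappa_m>h$.

*Weak smooth barriers.* The strong maximum principle is known for varifolds and $(m,h)$-sets of codimension one [SW, Sc, W1, W2], and for smooth submanifolds of any codimension [JT, DS]. For singular varieties of higher codimension, Y. Li [Li, Lemma 3.19] showed that a stationary integral varifold lying in a Euclidean half-space and touching its boundary has a definite amount of mass there. Menne [Me, §20] proved a Harnack inequality and a strong maximum principle for supersolutions on varifolds with a lower density bound. These are the closest antecedents of Theorem A(3) below when the barrier is smooth.

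*Singular barriers.* Ilmanen [I] proved a maximum principle for two singular minimal hypersurfaces. Wickramasekera [Wi, Theorem 19.1] proved the sharp form: two stationary integral $m$-varifolds of codimension one are disjoint if their supports meet in an $\mathcal H^{m-1}$-null set. Gama, Lira, Mari and Medeiros [GLMM] proved a barrier principle at infinity for certain nonsmooth barriers. They note that a sharp theorem allowing both the variety and the barrier to be singular is available only in codimension one.

### New results

A *Lipschitz boundary* means that $\Omega$ is locally, in smooth coordinates, the region above a Lipschitz graph. The constant $c_m>0$ depends only on $m$.

**Theorem A.** *Let $\Omega$ be $(m,h)$-convex with Lipschitz boundary. If $M$ is open in $\mathbb R^n$, it suffices that $\Omega$ be locally, after a rigid motion, the region above a continuous graph.*

1. *If $S\subset N$ is an $(m,h)$-set, then so is $S\cap\partial\Omega$. Moreover, each point of $\partial\Omega$ has a neighborhood $O$ and a radius $r_0>0$, both independent of $S$, such that*
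$$\mathcal H^m\{x\in S\cap\overline B_r(p): d(x)\le5^md(p)\}\ge c_mr^m\qquad(p\in S\cap O,\ r\le r_0).$$
2. *If $V$ is supported in $N$ and has mean curvature at most $h$, then its restrictions $W$ to $\partial\Omega$ and $W'$ to $\Omega$ both have mean curvature at most $h$.*
3. *Suppose also that $\Theta^m(\mu_V,\cdot)\ge\theta_0>0$ $\mu_V$-almost everywhere, as holds for integral varifolds. Then $\operatorname{spt}W'\cap\partial\Omega=\emptyset$. In particular, each component of $\operatorname{spt}V$ lies in $\Omega$ or in $\partial\Omega$.*
4. *If the boundary is $C^1$, then every varifold in $N$ satisfying (2) has mean curvature at most $h$.*

The next statement contains White's Theorems 1 and 5, which are the case where $E$ is empty near $p$.

**Corollary B.** *Let $N$ be a smooth manifold with boundary, with $\kappa_1+\dots+\kappa_m\ge h$ near $p\in\partial N$. Let $E\subset\partial N$ be the set where equality holds, and suppose*
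$$\liminf_{r\to0}r^{-m}\mathcal H^m(E\cap\overline B_r(p))<c_m .$$
*Then there is $\varepsilon>0$ such that $\operatorname{dist}(p,\operatorname{spt}V)\ge\varepsilon$ for every varifold in $N$ satisfying (2).*

The last theorem assumes no boundary regularity, and it does not assume $S\subset N$.

**Theorem C.** *Let $m\ge2$. Let $\Omega$ be any $(m,h)$-convex open set, let $S$ be an $(m,h)$-set, and put $K=S\setminus\Omega$.*

1. *If $\mathcal H^{m-2+1/m}(K)=0$, then $K=\emptyset$.*
2. *Suppose that, outside a closed $\mathcal H^{m-2+1/m}$-null set, $S$ is a smooth $m$-submanifold with $|H|\le h$. If $\mathcal H^{m-1}(K)=0$, then $K=\emptyset$.*

The interior singular set of an area-minimizing integral $m$-current has dimension at most $m-2$ [Al, DLS]. So Theorem C(2) applies to all such currents, away from their boundaries, in every codimension.

**Sharpness and limits.**

- The set $\Omega=\{|x_n|<|x_1|\}$ is $(m,0)$-convex. The plane $S=\mathbb R^m\times\{0\}$ lies in $\overline\Omega$ and meets $\partial\Omega$ in an $(m-1)$-plane. So the exponent $m-1$ in C(2) is optimal, and Theorem A needs some hypothesis on the boundary.
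- The density bound in A(3) cannot be dropped. As in [W1], take parallel planes with multiplicities $2^{-i}$ converging to the boundary of a half-space.
- I do not know whether C(1) holds with exponent $m-1$. For two stationary integral hypersurfaces it does, by [Wi]. The novelty of C(1) is that it allows every codimension and needs no bounds on mass or density.

The main estimate (§3) says that, up to curvature terms, $Ld^{1/m}\le0$ in every $(m,h)$-convex open set. For smoothly bounded Euclidean domains, related properties of the distance function were proved by Harvey–Lawson [HL] and Forstnerič [F]; see also [CM]. We combine this estimate with a covering argument (§2) and a smoothing procedure (§4). Theorem C(2) uses a second function comparable to $d$ (§6).

## 2. Supersolutions on $(m,h)$-sets

In this section $m=n$ is allowed. Let $S$ be an $(m,h)$-set, let $u:S\to[0,\infty)$ be lower semicontinuous, and fix $C_0\ge0$. We call $u$ a *supersolution at $x\in S$* if
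$$Lf(x)\ge-C_0u(x)$$
whenever $f$ is smooth and $f+u$ has a local minimum on $S$ at $x$. Positive multiples of supersolutions are supersolutions, and so is $u=0$.

**Lemma 1.** *Suppose smooth functions $u_j$ satisfy $u_j\to u$ and $Lu_j\le C_0u_j+o(1)$, both uniformly on a neighborhood of $x$ in $S$. Then $u$ is a supersolution at $x$.*

*Proof.* Adding $\operatorname{dist}(\cdot,x)^4$ to $f$ makes the minimum strict. Then $f+u_j$ has local minima on $S$ at points $x_j\to x$. At these points $0\le Lf+Lu_j$. Let $j\to\infty$. ∎

Put $\Lambda=h+1$. Given $p$, choose $R_0\le1/(4\Lambda)$ so that $\overline B_{R_0}(p)$ is compact and, for each $y$ in this ball, the function $r=\operatorname{dist}(\cdot,y)$ has smooth square and satisfies
$$|\operatorname{tr}_P\nabla^2(r^2/2)-m|\le r$$
on the ball. This choice can be made locally uniformly in $p$. On the ball we then have
$$\Lambda r\le\tfrac12,\qquad L(r^2)\le2m+1.\tag{3}$$

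**Lemma 2.** *Let $\max(m-2,0)<s\le m$ and $\eta>0$. There is $\delta=\delta(m,s,\eta)>0$ with the following property. Let $R\le R_0$, and let $K\subset\overline B_R(p)$ be compact with $\mathcal H^s(K)<\delta R^s$. Then there are finitely many balls $B_{r_i}(x_i)$ covering $K$, with $r_i\le\eta R$, and a smooth function $U\ge0$ on $\overline B_R(p)$, such that*
$$U(p)\le\eta R^{s+2-m},\qquad LU\le0,\qquad LU\le-r_i^{s-m}\ \text{ on }B_{2r_i}(x_i)\cap\overline B_R(p).$$

*Proof.* Fix a smooth function $\xi$ with values in $[0,1]$, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. For $a>0$ and $r\le2R$ put
$$b_a(r)=\exp\Big(-\int_0^r\xi(t/a)\big(\tfrac mt-\Lambda\big)dt\Big),\qquad G_a(r)=\int_r^{2R}t\,b_a(t)\,dt .$$
Then $b_a=1$ on $[0,2a]$, and
$$0\le-rb_a'\le(m-\Lambda r)b_a,\qquad b_a(r)\le e\min\{1,(3a/r)^m\}.$$
For $r=\operatorname{dist}(\cdot,y)$, the function $G_a(r)$ is smooth, and
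$$L\,G_a(r)\le-(m-\Lambda r)b_a-rb_a'\le0.$$
Where $r\le2a$, this gives $L\,G_a(r)\le-\frac12$. Hence, for any finite cover of $K$ with centers in $\overline B_R(p)$, the function
$$U=2\sum_ir_i^{s-m}G_{r_i}(\operatorname{dist}(\cdot,x_i))$$
satisfies both differential inequalities. It remains to choose the cover.

Take $B_{\sigma R}(p)$ as one of the balls. Its contribution to $R^{m-2-s}U(p)$ is at most
$$2e\,\sigma^{s-m}\int_0^2t\min\{1,(3\sigma/t)^m\}\,dt .$$
This tends to $0$ with $\sigma$, because $s>\max(m-2,0)$. Fix $\sigma<\min(\eta,1)$ so that it is at most $\eta/2$.

Next cover $K$ by finitely many balls centered on $K$ with $\sum r_i^s\le C(s)\delta R^s$. For small $\delta$ all these radii are less than $\sigma R/2$. Discard the balls centered in $B_{\sigma R/2}(p)$, since they lie in $B_{\sigma R}(p)$. Each remaining ball contributes at most $C(m,\sigma)r_i^sR^{2-m}$ to $U(p)$. For small $\delta$ the sum of these contributions is at most $\frac\eta2R^{s+2-m}$. ∎

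**Lemma 3.** *Suppose $u$ is a supersolution at every point of $S$. Let $p\in S$, $R\le R_0$ and $C_0R^2\le1$. If $t>0$ and $t\ge u(p)$, then*
$$\mathcal H^m\big(\{u\le2t\}\cap\overline B_R(p)\big)\ge c_mR^m .$$
*In particular, taking $u=0$ and $C_0=0$, every $(m,h)$-set satisfies $\mathcal H^m(S\cap\overline B_R(p))\ge c_mR^m$.*

Other measure bounds for $(m,h)$-sets were obtained by Santilli [Sa] by a different method.

*Proof.* Put $A=2m+2$, $\eta=1/(4A)$ and $c_m=\delta(m,m,\eta)$. If the inequality fails, apply Lemma 2 with $s=m$ to $K=\{u\le2t\}\cap\overline B_R(p)$. Put
$$f=\operatorname{dist}(\cdot,p)^2+AU,\qquad\lambda=R^2/(4t).$$
Let $x$ minimize $f+\lambda u$ on $S\cap\overline B_R(p)$. The value at $p$ is at most $R^2/2$. Therefore $x\in B_R(p)$ and $\lambda u(x)\le R^2/2$, so $x\in K$. By (3), $Lf(x)\le2m+1-A=-1$. But $Lf(x)\ge-C_0\lambda u(x)\ge-\frac12$, a contradiction. ∎

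**Lemma 4.** *Let $K=\{x\in S:u(x)=0\}$.*

(a) *If $u$ is a supersolution at every point of $S$, then $K$ is an $(m,h)$-set.*

(b) *Let $m\ge2$ and $0<\beta\le1$. Suppose $u$ is a supersolution at every point of $S\setminus K$, that $u\le C_1\operatorname{dist}(\cdot,K)^\beta$, and that $\mathcal H^{m-2+\beta}(K)=0$. Then $K=\emptyset$.*

*Proof.* We show in both cases that the closed set $K$ is an $(m,h)$-set. In case (b), Lemma 3 then forces $K=\emptyset$, since $\mathcal H^m(K)=0$.

Suppose $K$ is not an $(m,h)$-set. Then there are $p\in K$, a ball $B=B_R(p)$ with $R\le R_0$, a number $\gamma>0$ and a smooth $f$ such that
$$f(p)=0,\qquad f>0\text{ on }(K\cap\overline B)\setminus\{p\},\qquad Lf\le-\gamma\text{ on }\overline B .$$
Choose $\tau>0$ with $4C_0\tau<\gamma$. By compactness and lower semicontinuity, there are $\lambda>0$ and $\tau'\in(0,\tau)$ with
$$f+\tfrac\lambda2u>-\tau\text{ on }S\cap\overline B,\qquad f+\lambda u>\tau'\text{ on }S\cap\partial B .$$
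So $T=\{x\in S\cap\overline B:f+\lambda u\le\tau'\}$ is a compact subset of $B$, and $\lambda u<4\tau$ on $T$.

In case (a) put $F=f$. In case (b) put $F=f+AU$, where $A=2\lambda C_1(2m+1)$ and $U$ comes from Lemma 2 applied to $K\cap\overline B$ with $s=m-2+\beta$. Take $\eta$ so small that $AU(p)\le\tau'$ and every $r_i<\operatorname{dist}(T,M\setminus B)$.

Let $x$ minimize $F+\lambda u$ on $S\cap\overline B$. Comparison with $p$ shows that $x\in T$. Thus
$$LF(x)\le-\gamma<-C_0\lambda u(x),$$
so $u$ is not a supersolution at $x$. This proves (a).

In case (b) it follows that $x\in K$, so $x\in B_{r_i}(x_i)$ for some $i$. On $S\cap\overline B_{r_i}(x)$ we have $F\ge F(x)-\lambda C_1r_i^\beta$. Hence
$$\widetilde F=F+2\lambda C_1r_i^{\beta-2}\operatorname{dist}(\cdot,x)^2$$
is larger on $S\cap\partial B_{r_i}(x)$ than at $x$. So it has a local minimum on $S$ at a point of $B_{r_i}(x)\subset B_{2r_i}(x_i)$. At that point
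$$0\le L\widetilde F\le-\gamma-Ar_i^{\beta-2}+2\lambda C_1(2m+1)r_i^{\beta-2}=-\gamma,$$
a contradiction. ∎

## 3. The distance to an $(m,h)$-convex barrier

From now on $\Omega$ is $(m,h)$-convex.

**Lemma 5.** *Let $Y$ be a Riemannian manifold and let $G(y,z)$ be smooth near $(x,q)\in Y\times Z$. Suppose $G|_{Y\times Z}$ has a local maximum at $(x,q)$, and $\nabla_zG\ne0$ there. Then for all orthonormal $e_1,\dots,e_m\perp\nabla_zG$ and all $a_1,\dots,a_m\in T_xY$,*
$$\sum_i\nabla^2G\big((a_i,e_i),(a_i,e_i)\big)\le-h|\nabla_zG| .$$

*Proof.* Choose a linear map $T$ with $Te_i=a_i$. Apply (1) to $f(z)=G(\exp_x(T\exp_q^{-1}z),z)$. Since $\nabla_yG(x,q)=0$, we have $\nabla f(q)=\nabla_zG$, and $\nabla^2f(e_i,e_i)$ is the $i$-th summand. ∎

We work near a point of $Z$, well inside a small, precompact, geodesically convex ball. Let $-k\le0$ be a lower bound for the sectional curvature on this ball. In $\Omega$, the function $d$ is locally semiconcave with $\nabla^2d\le C/d$, because it is an infimum of distances to points. By Alexandrov's theorem it has a second-order expansion almost everywhere.

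Define
$$g(t)=\int_0^t\tau^{\frac1m-1}e^{-2h\tau}d\tau,\qquad u=g(d),\qquad w=\sqrt u .$$
The functions $g$ and $\sqrt g$ are increasing and concave, and
$$mt\,g'(t)=me^{-2ht}t^{1/m}\le g(t)\le mt^{1/m}.\tag{4}$$
So each $f\in\{u,w\}$ is locally semiconcave in $\Omega$, with
$$|\nabla f|\le f/d,\qquad\nabla^2f\le Cf/d^2.\tag{5}$$

**Proposition 6.** *At almost every point of $\Omega$ in this neighborhood, for every $m$-plane $P$,*
$$\operatorname{tr}_P\nabla^2u+h|\nabla u|\le ku,\qquad\operatorname{tr}_P\nabla^2w+h|\nabla w|\le kw-\frac{|\nabla^Pw|^2}w.\tag{6}$$

*Proof.* Let a smooth $\varphi$ touch $d$ from below at $x\in\Omega$. Put $t=d(x)$ and let $q\in Z$ be a nearest point to $x$. The function
$$G(y,z)=\varphi(y)-\operatorname{dist}(y,z)$$
has a local maximum on $M\times Z$ at $(x,q)$. Identify tangent spaces by parallel transport along the segment from $q$ to $x$, and let $\nu$ be its unit tangent. Then $\nabla\varphi(x)=\nu=\nabla_zG$.

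The second variation formula, applied to the field interpolating linearly between $b$ and $a$, gives
$$\nabla^2\operatorname{dist}\big((a,b),(a,b)\big)\le\frac{|(a-b)^\perp|^2}t+kt\qquad(|a|,|b|\le1).$$
Here $\perp$ denotes the component orthogonal to $\nu$.

Put $s=|\nabla^P\varphi(x)|$ and $c=\sqrt{1-s^2}$. Since $m<n$, there are orthonormal $e_1,\dots,e_m\perp\nu$ such that
$$p_i=e_i\quad(i<m),\qquad p_m=ce_m+s\nu$$
is an orthonormal basis of $P$. For $0<\lambda\le1$, apply Lemma 5 with $a_i=p_i/\lambda$ and multiply by $\lambda^2$:
$$\operatorname{tr}_P\nabla^2\varphi\le-h\lambda^2+\frac{(m-1)(1-\lambda)^2+(c-\lambda)^2}t+mkt .$$
By continuity this also holds for $\lambda=0$.

Choose $\lambda=1-(1-c)/m$. The numerator becomes $(1-\frac1m)(1-c)^2$. Since $1-c\le s^2\le1$ and $1-\lambda^2\le2s^2$, we obtain
$$\operatorname{tr}_P\nabla^2\varphi+h\le\Big(\frac{1-1/m}t+2h\Big)s^2+mkt=-\frac{g''(t)}{g'(t)}s^2+mkt .$$

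At a point where $d$ has a second-order expansion, take $\varphi$ to be its Taylor polynomial minus $\delta\operatorname{dist}(\cdot,x)^2$, and let $\delta\to0$. Thus $d$ satisfies the same inequality there. Multiplying by $g'(t)$ and using (4) gives the first inequality in (6). The second follows from
$$\nabla^2w=\frac{\nabla^2u}{2w}-\frac{\nabla w\otimes\nabla w}w.\qquad∎$$

## 4. Smoothing

Constants in this section are independent of $\varepsilon$.

**Proposition 7.** *Every point of $Z$ is the center of a ball $B$ on which the following hold as $\varepsilon\to0$.*

(a) *There are smooth $u_\varepsilon$ with $u_\varepsilon\to u$ and $Lu_\varepsilon\le ku_\varepsilon+o(1)$, uniformly on compact subsets of $\Omega\cap B$.*

(b) *Under the hypotheses of Theorem A, there are smooth $w_\varepsilon$ converging uniformly to $w$ on $B$, with $w_\varepsilon>0$ and $Lw_\varepsilon\le Cw_\varepsilon$ on $N\cap B$.*

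(c) *If the boundary is $C^1$, then also $\nabla w_\varepsilon\cdot\nu_N\ge cw_\varepsilon/\varepsilon$ on $\partial\Omega\cap B$, with $c>0$.*

*Proof.* We use the Riemannian convolution of Greene and Wu [GW], with a kernel that need not be radial. Let $\chi(x,v)$ be smooth on the tangent bundle over a neighborhood of $\overline B$. Assume it is supported in $|v|\le1$ and that $\int_{T_xM}\chi^2dv=1$. Put $\Gamma_x=T_xM\cap\operatorname{spt}\chi$. For $f\in\{u,w\}$ define
$$f_\varepsilon(x)=\int_{T_xM}f(\exp_x\varepsilon v)\,\chi(x,v)^2dv .$$
The substitution $y=\exp_x\varepsilon v$ shows that $f_\varepsilon$ is smooth. Clearly $f_\varepsilon\to f$ uniformly.

**A differential inequality.** Fix $x$ such that $\exp_x(\varepsilon\Gamma_x)\subset\Omega$. Let $x(t)$ be a geodesic with $x(0)=x$ and unit velocity $a$. Let $v(t)$ be the parallel transport of $v$ along it, and put $y(t)=\exp_{x(t)}\varepsilon v(t)$. We use three facts.

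- By the Jacobi equation, $y'(0)=J_va$, where the linear map $J_v$ differs from parallel transport by $O(\varepsilon^2)$.
- The covariant acceleration $y''(0)$ is $O(\varepsilon)$. Indeed, it depends smoothly on $\varepsilon v$ and vanishes when $\varepsilon v=0$.
- The first two derivatives of $\chi(x(t),v(t))^2$ at $t=0$ are $O(|\chi|)$ and $O(1)$ respectively. Both vanish if $v\notin\Gamma_x$, or if $\chi$ depends only on $|v|$.

By semiconcavity, the second difference quotients of $f(y(t))\chi(x(t),v(t))^2$ are bounded above, uniformly in $v$ and small $t$. They converge for almost every $v$. By Fatou's lemma, $\nabla^2f_\varepsilon(a,a)$ is at most the integral of their limit.

Let $p_1,\dots,p_m$ be an orthonormal basis of $P$, and put $P_v=J_vP$. The eigenvalues of $\sum J_vp_i\otimes J_vp_i$ on $P_v$ lie between $\theta:=1-C\varepsilon^2$ and $1+C\varepsilon^2$. The upper Hessian bound in (5) therefore gives
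$$\sum_i\nabla^2f(J_vp_i,J_vp_i)\le\theta\operatorname{tr}_{P_v}\nabla^2f+C\varepsilon^2f/d^2 .$$
Also,
$$\nabla f_\varepsilon(x)=\int\chi^2J_v^{\mathsf T}\nabla f\,dv+O\Big(\int_{\Gamma_x}f\,dv\Big),\tag{7}$$
and the error term is absent for a radial kernel. Together with the gradient bound in (5), these facts yield
$$\begin{aligned}\operatorname{tr}_P\nabla^2f_\varepsilon+h|\nabla f_\varepsilon|\le\int_{\Gamma_x}\Big\{&\theta\chi^2\big(\operatorname{tr}_{P_v}\nabla^2f+h|\nabla f|\big)+C\chi^2\Big(\frac\varepsilon d+\frac{\varepsilon^2}{d^2}\Big)f\\&+C'\big(|\chi|\,|\nabla^{P_v}f|+f\big)\Big\}\,dv.\end{aligned}\tag{8}$$
In the integrand, $f$ and $d$ are evaluated at $y=\exp_x\varepsilon v$. For a radial kernel, $C'=0$.

**(a)** Use a radial kernel, take $f=u$, and apply (6) and (8).

**(b)** Suppose first that $\Omega$ is the region above a Lipschitz graph. In those coordinates, $\exp_x\varepsilon v=x+\varepsilon v+O(\varepsilon^2)$. Choose $\chi$ supported close to $v=\partial_n/(2|\partial_n|)$. Then, for small $\varepsilon$,
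$$d(y)\ge c\varepsilon\qquad(x\in N\cap B,\ v\in\Gamma_x).$$
Since $|d(y)-d(x)|\le\varepsilon$, the number $d(y)$ is comparable to $d(x)+\varepsilon$. By (4), $w(y)$ is comparable to $w_\varepsilon(x)$, and both are positive.

Apply (8) with $f=w$. The negative term in (6) absorbs the cross term, because
$$C'|\chi|\,|\nabla^{P_v}w|\le\theta\chi^2\frac{|\nabla^{P_v}w|^2}w+Cw .$$
All remaining terms are at most $Cw(y)$. Hence $Lw_\varepsilon\le Cw_\varepsilon$.

Now suppose that $M$ is Euclidean and the graph is only continuous. Here $k=0$, and $(N\cap\overline B)+\varepsilon e_n$ is a compact subset of $\Omega$. Let $w_\varepsilon$ be an ordinary mollification of $w(\cdot+\varepsilon e_n)$, at a radius smaller than the distance from this compact set to $Z$. By (6) and semiconcavity, $w_\varepsilon>0$ and $Lw_\varepsilon\le0$ on $N\cap B$.

**(c)** Use the kernel from the Lipschitz case, and let $x\in\partial\Omega\cap B$. Where it exists, $\nabla d(y)$ is the tangent to a segment of length at most $\varepsilon$. This segment leaves $\partial\Omega$ along the inward normal at a point within $2\varepsilon$ of $x$. By continuity of the normal, $J_v^{\mathsf T}\nabla d(y)\cdot\nu_N(x)\ge\frac12$ for small $\varepsilon$.

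By (4), $|\nabla w(y)|\ge cw(y)/d(y)\ge cw(y)/\varepsilon$. So (7) gives $\nabla w_\varepsilon\cdot\nu_N\ge(c/\varepsilon-C)w_\varepsilon$, which proves (c). ∎

## 5. Proofs of Theorem A, Corollary B and Theorem C(1)

All the assertions are local. Let $B$ be a ball as in Proposition 7.

**Theorem C(1).** Suppose $K\neq\emptyset$ and center $B$ at a point of $K$. By Proposition 7(a) and Lemma 1, $u$ is a supersolution at each point of $S\cap B\cap\Omega$. Its zero set in $S\cap B$ is $K\cap B$. By (4), $u\le m\operatorname{dist}(\cdot,K\cap B)^{1/m}$. Lemma 4(b), with $\beta=1/m$, gives $K\cap B=\emptyset$, a contradiction. ∎

**Theorem A(1).** By Proposition 7(b) and Lemma 1, $w$ is a supersolution at every point of $S\cap B$, with a constant independent of $S$. By Lemma 4(a), its zero set $S\cap\partial\Omega$ is an $(m,h)$-set.

If $d(p)=0$, the measure bound follows from Lemma 3 applied to $S\cap\partial\Omega$. If $d(p)>0$, apply Lemma 3 to $w$ with $t=w(p)$. We may assume $e^{-2hd}\ge4/5$ on $B$. Then (4) shows that $w(x)\le2w(p)$ implies $d(x)\le5^md(p)$. ∎

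For the remaining parts we use Moser's logarithmic test function. Take $\zeta\in C_c^\infty(B)$ and put
$$Y_\varepsilon=\zeta^2\nabla\log w_\varepsilon$$
near $N$, cut off away from $N$. For any varifold $V$ supported in $N$, Proposition 7(b) and Young's inequality give
$$\Phi_V(Y_\varepsilon)+\frac12\int\zeta^2|\nabla^P\log w_\varepsilon|^2\,dV(x,P)\le\int\big(C\zeta^2+2|\nabla\zeta|^2\big)d\mu_V=:C_V.\tag{9}$$

**Theorem A(4).** Let $X$ be supported where $\zeta=1$. By Proposition 7(c), there is a constant $A$ such that $(X+A\varepsilon Y_\varepsilon)\cdot\nu_N\ge0$ for all small $\varepsilon$. Using (2), the subadditivity of $\Phi_V$, and (9), we get
$$0\le\Phi_V(X)+A\varepsilon\,\Phi_V(Y_\varepsilon)\le\Phi_V(X)+A\varepsilon C_V .$$
So $\Phi_V(X)\ge0$. A nonnegative partition of unity gives the same for all $X$. ∎

**Theorem A(2).** Write $\delta V(X)=-\int H\cdot X\,d\mu_V$ with $|H|\le h$. Since $\Phi_V(Y_\varepsilon)\ge0$, (9) gives
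$$\int\zeta^2|\nabla^P\log w_\varepsilon|^2dV\le2C_V .$$
Fix a smooth function $\xi$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put $\phi=\xi(T^{-1}\log w_\varepsilon)$. For $X$ supported where $\zeta=1$, testing with $\phi X$ gives
$$\Big|\int\phi\,(\operatorname{div}_PX+H\cdot X)\,dV\Big|\le\int|\nabla^P\phi|\,|X|\,dV\le\frac CT,$$
with $C$ independent of $\varepsilon$ and $T$.

Let $\varepsilon\to0$ and then $T\to\infty$. On $N$, the function $\phi$ tends boundedly to the indicator of $\Omega$. Hence
$$\delta W'(X)=-\int_\Omega H\cdot X\,d\mu_V .$$
Subtracting from the formula for $\delta V$ gives the corresponding formula for $W$. ∎

**Theorem A(3).** The varifold $W'$ has bounded mean curvature. Its density is at least $\theta_0$ at $\mu_{W'}$-almost every point, since $\Omega$ is open. By the monotonicity formula its density is upper semicontinuous [Si, §§17, 40]. So the density is at least $\theta_0$ on all of $\operatorname{spt}W'$. The density comparison theorem [Si, §3] now gives
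$$\theta_0\,\mathcal H^m(\operatorname{spt}W'\cap\partial\Omega)\le\mu_{W'}(\partial\Omega)=0.$$
By part (1), applied to $S=\operatorname{spt}W'$, this intersection is empty. Thus $\operatorname{spt}V$ is the disjoint union of the closed sets $\operatorname{spt}W\subset\partial\Omega$ and $\operatorname{spt}W'\subset\Omega$. ∎

**Corollary B.** Extend a small neighborhood of $p$ in $N$ to a manifold $M$ without boundary, so that the interior of $N$ is $(m,h)$-convex in $M$. Suppose varifolds $V_j$ satisfy (2) and $\operatorname{dist}(p,\operatorname{spt}V_j)\to0$. By Theorem A(4), their supports are $(m,h)$-sets in $M$. A subsequence converges to an $(m,h)$-set $S\subset N$ containing $p$.

Let $\tilde d$ be the signed distance to $\partial N$, positive inside. At $q\in S\cap\partial N$, the function $\tilde d-A\tilde d^2$ has a local minimum on $S$ for every $A>0$. Letting $A\to\infty$ in $L(\tilde d-A\tilde d^2)(q)\ge0$ gives $\kappa_1+\dots+\kappa_m\le h$ at $q$.

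So $S\cap\partial N\subset E$. Theorem A(1) then gives $\mathcal H^m(E\cap\overline B_r(p))\ge c_mr^m$ for all small $r$, contrary to the hypothesis. ∎

## 6. Proof of Theorem C(2)

Let $\Sigma$ be a smooth $m$-submanifold with second fundamental form $\mathrm{II}$ and mean curvature vector $H=\operatorname{tr}\mathrm{II}$, where $|H|\le h$. We work near a point $p\in\Sigma\cap Z$.

For $x\in\Sigma$, split $v\in T_xM$ as $v^\top+v^\perp$, tangent and normal to $\Sigma$. Fix a small $r_0>0$ and put
$$Z_x=\{v\in T_xM:|v|\le r_0,\ \exp_xv\in Z\}.$$
Define $\rho=0$ on $\Sigma\cap Z$, and
$$\rho(x)=\inf\Big\{\frac{|v|^2}{|v^\perp|}:v\in Z_x,\ v^\perp\ne0\Big\}\qquad(x\in\Sigma\cap\Omega).$$
In Euclidean space, this is the diameter of the smallest ball that is tangent to $\Sigma$ at $x$ and meets $Z$. This two-point function, and the reflection used below, are adapted from the noncollapsing arguments of Andrews [An] and Brendle [Br].

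**Proposition 8.** *Near $p$, the function $\rho$ is lower semicontinuous and $d\le\rho\le Cd$. If a smooth function $\psi$ on $\Sigma$ touches $\rho$ from below at $x\in\Sigma\cap\Omega$, then at $x$*
$$\Delta_\Sigma\psi\le C(|\nabla\psi|+\psi).$$
*The constant $C$ does not depend on $x$ or $\psi$.*

*Proof.* **Step 1: comparison with $d$.** Clearly $\rho\ge d$. Suppose $x_j\to p$, with $d_j=d(x_j)>0$ and $\rho(x_j)/d_j\to\infty$. Identify $T_{x_j}M$ isometrically with $\mathbb R^n$ so that $T_{x_j}\Sigma=\mathbb R^m\times\{0\}$. Put
$$E_j=(d_j^{-1}Z_{x_j})\cap\overline B_2(0).$$
Every $y\in E_j$ satisfies $|y|\ge1$ and $|y^\perp|\le4d_j/\rho(x_j)\to0$. Some point of $E_j$ has norm $1$.

Let $y_j$ maximize $f(y)=m|y^\perp|^2-|y^\top|^2$ on $E_j$. Then $f(y_j)\ge-1$. So, after passing to a subsequence, $y_j$ converges to a unit vector $y\in\mathbb R^m\times\{0\}$. In particular, for large $j$ the point $y_j$ is a local maximum of $f$ on $d_j^{-1}Z_{x_j}$, and $\nabla f(y_j)\ne0$.

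The rescaled metrics in normal coordinates converge smoothly to the Euclidean metric. Hence (1) implies $\operatorname{tr}_Q\nabla^2f\le0$ for every $m$-plane $Q\perp y$. Take $Q$ spanned by $m-1$ tangent directions orthogonal to $y$ and one normal direction. The trace is $-2(m-1)+2m>0$, a contradiction. So $\rho\le Cd$ near $p$.

By compactness, the infimum defining $\rho$ is attained and $\rho$ is lower semicontinuous. Near $p$, minimizers satisfy $|v|\le\rho<r_0$.

**Step 2: the test function.** Let $v$ be a minimizer at $x$, and put
$$q=\exp_xv,\qquad\ell=|v|,\qquad\omega=v/\ell,\qquad a=|v^\perp|,\qquad\sigma=|\omega^\top| .$$
At $x$ we have $\psi a=\ell^2$ and $a\le\ell\le\psi\le C\ell$. Thus $a$, $\ell$ and $\psi$ are comparable, and they are small near $p$.

Extend $\nu=v^\perp/a$ to a unit normal field on $\Sigma$ with constant coefficients in a fixed smooth orthonormal normal frame. On $\Sigma\times M$ define
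$$A(y,z)=\langle\exp_y^{-1}z,\nu(y)\rangle,\qquad D(y,z)=\operatorname{dist}(y,z)^2,\qquad G=\psi(y)A-D .$$
By the definition of $\rho$, we have $G\le0$ on $\Sigma\times Z$ near $(x,q)$, and $G(x,q)=0$.

Identify $T_qM$ with $T_xM$ by parallel transport. For $\xi\in T_x\Sigma$ and $\zeta\in T_qM$ of norm at most $1$, we have
$$\begin{aligned}
dA(\xi,\zeta)&=\langle\zeta,\nu\rangle+O(\ell),\\
dD(\xi,\zeta)&=2\langle v,\zeta-\xi\rangle,\\
\nabla^2A\big((\xi,\zeta),(\xi,\zeta)\big)&=-\langle\mathrm{II}(\xi,\xi),\nu\rangle+O(\ell+|\zeta-\xi|),\\
\nabla^2D\big((\xi,\zeta),(\xi,\zeta)\big)&=2|\zeta-\xi|^2-2\langle\mathrm{II}(\xi,\xi),v\rangle+O(\ell^2).
\end{aligned}\tag{10}$$
The formulas for $D$ are the first and second variation formulas. The function $A$ has uniformly bounded $C^3$ norm, so its formulas need only be checked at $q=x$, and for the Hessian only with $\zeta=\xi$. In that case, the geodesics $y(t)$ of $\Sigma$ and $z(t)$ of $M$ with initial velocity $\xi$ satisfy
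$$\exp_{y(t)}^{-1}z(t)=-\tfrac{t^2}2\mathrm{II}(\xi,\xi)+O(t^3),$$
which gives the stated Hessian.

**Step 3: the cancellation.** Let $p_1,\dots,p_m$ be an orthonormal basis of $T_x\Sigma$. Put $\omega_i=\langle\omega,p_i\rangle$ and $\psi_i=d\psi(p_i)$. The equation $\nabla_yG=0$ gives
$$\psi_i=-2\ell\omega_i/a+O(\ell),\qquad\text{so}\qquad\sigma\le C(|\nabla\psi|+\ell).\tag{11}$$
Also $\nabla_zG=\psi\nu-2v+O(\ell^2)$.

The relation $\psi a=\ell^2$ shows that $|\psi\nu-2v|=\psi$. It also shows that the orthonormal vectors $p_i-2\omega_i\omega$ are perpendicular to $\psi\nu-2v$. Hence $\nabla_zG\ne0$ for small $\ell$, and there are orthonormal vectors
$$e_i=p_i-2\omega_i\omega+O(\ell)$$
perpendicular to $\nabla_zG$.

Evaluate all derivatives in the directions $(p_i,e_i)$. Then $dA(p_i,e_i)=-2a\omega_i/\ell+O(\ell)$. By (10) and (11), up to errors $O(\ell\sigma+\ell^2)$,
$$2\sum_i\psi_i\,dA=8\sigma^2,\qquad\psi\sum_i\nabla^2A=-\psi\langle H,\nu\rangle,\qquad\sum_i\nabla^2D=8\sigma^2-2a\langle H,\nu\rangle .$$
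Lemma 5 says that
$$a\,\Delta_\Sigma\psi+2\sum_i\psi_i\,dA+\psi\sum_i\nabla^2A-\sum_i\nabla^2D\le-h\psi+O(\ell^2).$$
The terms $8\sigma^2$ cancel, leaving
$$a\,\Delta_\Sigma\psi\le-h\psi+(\psi-2a)\langle H,\nu\rangle+C\ell(\sigma+\ell).$$
Since $|\psi-2a|\le\psi$ and $|H|\le h$, the first two terms on the right have nonpositive sum. Divide by $a$ and use (11). ∎

*Proof of Theorem C(2).* Suppose $p\in K$ lies in the smooth part of $S$, and let $\Sigma$ be a small neighborhood of $p$ in $S$.

Apply §2 with $\Sigma$ as both the ambient manifold and the set, and with $h$ and $C_0$ both equal to the constant $C$ of Proposition 8. The operator is then $Lf=\Delta_\Sigma f+C|\nabla f|$. Proposition 8 says that $\rho$ is a supersolution at every point outside its zero set $K\cap\Sigma$. It also gives $\rho\le C\operatorname{dist}_\Sigma(\cdot,K\cap\Sigma)$.

Since $\mathcal H^{m-1}(K)=0$, Lemma 4(b) with $\beta=1$ gives $K\cap\Sigma=\emptyset$, a contradiction. So $K$ lies in the exceptional $\mathcal H^{m-2+1/m}$-null set. By Theorem C(1), $K$ is empty. ∎
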